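\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[vmargin=1in,hmargin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setenumerate[0]{label=(\alph*)}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ED}{\mathcal{E}^{\mathrm{DIFF}}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SW}{SW}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
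\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\title[The Thom conjecture in families]{The Thom conjecture in families and fake families of algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of the Thom conjecture for families of surfaces. Suppose that the members of a smooth family of embedded surfaces in a symplectic 4-manifold with $b_1=0$ have positive genus and area, and exceed the adjunction bound by $n$ handles, where $n$ is less than their self-intersection. Then an explicit cohomology class on the $(n+1)$-fold fiber product vanishes. For $n=0$, the adjunction formula holds in the integral cohomology of the total space. For surfaces in $D^4$ bounding a quasipositive knot, we obtain a relation for every $n$. These relations fail for locally flat surfaces, which gives topological families of stabilized complex curves, with any number of handles, that cannot be smoothed. We also show that the smooth symmetries of any genus-minimizing surface of degree at least four in $\CP^2$ are conjugate into the monodromy group of plane curves.
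\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed, connected, oriented surface of genus $g\geq 1$, smoothly embedded in a closed symplectic 4-manifold $(X,\omega)$ with canonical class $K_X$. The \textit{excess genus} of $\Sigma$ is the integer $n$ defined by
\[ 2g-2 = K_X\cdot\Sigma+\Sigma^2+2n. \]
Complex curves have $n=0$. The Thom conjecture, proved by Kronheimer--Mrowka \cite{KM94} for $\CP^2$ and extended in \cite{MST,OS}, gives $n\geq 0$ whenever $\Sigma^2$ and $[\omega]\cdot\Sigma$ are positive.

This paper asks what becomes of that inequality when $\Sigma$ moves. Which surface bundles embed fiberwise in $X$, and how do the answers for algebraic, smooth and locally flat surfaces differ? Over a circle, this is essentially a question about mapping classes. A surface is \textit{flexible} if all of its mapping classes extend over $X$, and a characteristic surface is \textit{spin-flexible} if all those preserving its Rochlin form do. Lehman and Lewis \cite{LL} proved that plane curves are topologically (spin) flexible, and left the smooth case open in degrees $d\geq 6$. Lehman \cite{Leh} proved that one trivial handle makes a plane curve smoothly (spin) flexible. Thus mapping classes cannot tell the two categories apart once a handle is added.

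We find a constraint on smooth families over an arbitrary base, and it persists as handles are added. Let $\cS\subset X\times B$ be a smooth family of embedded surfaces over a compact manifold $B$. Write $e,\nu\in H^2(\cS;\Z)$ for the Euler classes of its vertical tangent bundle $T$ and its normal bundle $N$. Along $\cS$, the bundle $TX$ has one complex structure coming from $\omega$ and another coming from the splitting $T\oplus N$. Their spin$^c$ structures differ by a class $\epsilon\in H^2(\cS;\Z)$, the \textit{defect class} (Definition \ref{defect}). It satisfies
\[ 2\epsilon = c_1(X)-e-\nu, \]
and has degree $n$ on each fiber. Let $\cS^m$ be the $m$-fold fiber product of $\cS$ over $B$, and let $\Delta_{ij}\in H^2(\cS^m;\Z)$ be dual to the diagonal $\{x_i=x_j\}$. For $a\in H^2(\cS)$, with pullback $a_i$ from the $i$th factor, define the \textit{secant class}
\begin{equation}\label{secant}
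\Theta_m(a)=a_1\,(a_2-\Delta_{12})\cdots(a_m-\Delta_{1m}-\cdots-\Delta_{m-1,m})\in H^{2m}(\cS^m).
\end{equation}

\begin{restatable}{maintheorem}{thmA}\label{A}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $b_1(X)=0$. Let $\cS\subset X\times B$ be a smooth family whose fiber $\Sigma$ has positive genus, satisfies $[\omega]\cdot\Sigma>0$, and has excess genus $0\leq n<\Sigma^2$. Then
\[ \Theta_{n+1}(\epsilon)=0\in H^{2n+2}(\cS^{n+1};\Z). \]
In particular, if $n=0$, then $\epsilon=0$, and the adjunction formula $c_1(X)=e+\nu$ holds in $H^2(\cS;\Z)$.
\end{restatable}

The fibers need not be symplectic, and they may be knotted in any way. When $B$ is a point, $\Theta_m(\epsilon)$ integrates to $n(n-1)\cdots(n-m+1)$. So the classical inequality $n\geq0$ says exactly that some secant class vanishes, and the index $n+1$ cannot be lowered. The case $n=0$ already forces smooth families in $\CP^2$ to resemble algebraic ones.

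\begin{restatable}{maincorollary}{corB}\label{B}
Let $\cS\subset\CP^2\times B$ be a smooth family of surfaces of degree $d\geq3$ and genus $\binom{d-1}{2}$. Write its dual class as $dh+k$, where $h$ is the hyperplane class and $k\in H^2(B;\Z)$. Then $3(d-1)^2k=0$, and all Miller--Morita--Mumford classes of $\cS$ of positive degree vanish rationally. If $B$ is a closed oriented surface, then $\cS$ has signature zero and $\cS\to\CP^2$ has degree zero.
\end{restatable}

The number $3(d-1)^2$ is the degree of the discriminant of plane curves.

\vspace{0.2cm}

\noindent\textbf{Families in the 4-ball.} For surfaces in $D^4$ the bound on $n$ disappears, and the relation involves only the abstract surface bundle. Write $g_4(K)$ for the smooth slice genus of a knot $K$.

\begin{restatable}{maintheorem}{thmC}\label{C}
Let $K\subset S^3$ be a quasipositive knot and let $n\geq0$. If $\cF\subset D^4\times B$ is a smooth family of surfaces with boundary $K$ and genus $g_4(K)+n$, then
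\[ \Theta_{n+1}(-e/2)=0\in H^{2n+2}(\cF^{n+1};\Q). \]
\end{restatable}

\noindent\textbf{Fake families.} Every one of these relations fails for locally flat surfaces. Let $F\#nU$ denote the connected sum of a surface $F$ with $n$ unknotted tori, and let $\mathbb{T}^m$ be the $m$-dimensional torus.

\begin{restatable}{maintheorem}{thmD}\label{D}
\leavevmode
\begin{enumerate}
\item Let $K$ be a strongly quasipositive knot of genus at least two, and let $F\subset D^4$ be a pushed in Seifert surface of minimal genus. For every $n\geq0$ there is a surface bundle over $\mathbb{T}^{n+1}$ which is realized by a topological family in $D^4$ with fibers topologically isotopic to $F\#nU$, but by no smooth family in $D^4$ with boundary $K$.
\item Let $C\subset\CP^2$ be a smooth curve of degree $d\geq4$. For every $0\leq n<d^2$ there is a topological family in $\CP^2$ over $\mathbb{T}^{n+1}$, with fibers topologically isotopic to $C\#nU$, which is not homotopic to a smooth family.
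\end{enumerate}
\end{restatable}

We call these \textit{fake families}. Part (a) applies to the Milnor fiber of $x^2+y^5$. For this one curve, no number of stabilizations makes the smooth and topological embedding problems for bundles agree.

\vspace{0.2cm}

\noindent\textbf{Symmetries of genus-minimizing surfaces.} Let $\ED(X,\Sigma)\leq\Mod(\Sigma)$ be the group of mapping classes induced by orientation preserving diffeomorphisms of $(X,\Sigma)$ that fix $\partial X$ pointwise. Suppose that $X$ is a simply connected projective surface, $L$ is ample, and $C\in|L|$ is a smooth curve of genus at least two. If $r$ is the divisibility of $K_X+L$, adjunction gives an $r$-spin structure $\psi_C$ on $C$. The monodromy group $\Gamma_L$ of $|L|$ lies in both $\ED(X,C)$ and the stabilizer $\Mod(C)[\psi_C]$. It equals this stabilizer for plane curves of degree at least four \cite{SaQ,Sa,CS}, and whenever $L$ is sufficiently ample \cite{BS}. In those cases, algebraic curves are the most symmetric surfaces of minimal genus.

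\begin{restatable}{maintheorem}{thmE}\label{E}
Let $C\in|L|$ be a smooth ample curve of genus at least two on a simply connected projective surface $X$. Let $\Sigma\subset X$ be any smoothly embedded surface with the genus and homology class of $C$. Then some orientation preserving diffeomorphism $\Sigma\to C$ conjugates $\ED(X,\Sigma)$ into $\Mod(C)[\psi_C]$. If $\Gamma_L=\Mod(C)[\psi_C]$, then $\ED(X,C)=\Gamma_L$.
\end{restatable}

The inclusion can be far from an equality, as the surfaces of Baykur--Sunukjian \cite{BaSu} show. Taking $\Sigma=C$ answers the question of Lehman and Lewis: plane curves of degree at least six are not smoothly (spin) flexible. Theorem \ref{E} shows that knotting them does not help.

\begin{restatable}{maincorollary}{corF}\label{F}
\leavevmode
\begin{enumerate}
\item For $d\geq6$, the least genus of a smoothly (spin) flexible surface of degree $d$ in $\CP^2$ is $\binom{d-1}{2}+1$.
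\item Let $F\subset D^4$ be the Milnor fiber of an isolated plane curve singularity not of type $A$ or $D$, and assume that $F$ has genus at least five. Then $\ED(D^4,F)$ is the geometric monodromy group of the singularity.
\end{enumerate}
\end{restatable}

\begin{rmk}[\textbf{Earlier work on families}]
Baraglia \cite{Bar} proved an adjunction inequality for the one-parameter Seiberg--Witten invariants, and Proposition \ref{vanishing} below is a statement of the same kind. Auckly--Ruberman \cite{AR} found families of embeddings that are trivial topologically but not smoothly. Non-smoothable bundles of 4-manifolds over tori were built from commuting homeomorphisms in \cite{KKN,BK}, and our examples follow that pattern. To our knowledge, gauge theory has not previously given relations among the characteristic classes of an embedded surface bundle.
\end{rmk}

\subsection{General overview}

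\subsubsection{Theorems \ref{A} and \ref{C}} Over $\cS^{n+1}$, each surface carries $n+1$ marked points. We blow them up and choose a spin$^c$ structure for which the proper transform violates the adjunction inequality. The neck stretching argument of \cite{KM94} shows that the families Seiberg--Witten invariant of the blow-up is zero. The families blow-up formula of Liu \cite{Liu03} and Tomlin \cite{Tom} shows that it is $\pm\Theta_{n+1}(\epsilon)$. The idea of blowing up moving points in succession comes from Liu's work on curve counting \cite{Liu00}. The hypothesis $n<\Sigma^2$ keeps the square of the proper transform nonnegative, and we do not remove it in the closed case. In $D^4$ it costs nothing, since the surfaces can be capped off in $\CP^2$ with arbitrarily large degree.

\subsubsection{Theorem \ref{D}} As observed in \cite{LL}, work of Conway--Powell \cite{CP} allows one to drag a handle of $F$ around a curve by a topological isotopy. We run the first trivial handle around this handle, the second around the first, and so on. In the resulting family $n+1$ handles move independently, although only $n$ were added. The secant class detects this.

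\subsubsection{Theorem \ref{E}} We apply the case $n=0$ to bundles over a wedge of circles. The vanishing of $\epsilon$ gives an $r$th root of the vertical tangent bundle, and hence an invariant $r$-spin structure.

\subsection{Outline of the paper} Section 2 introduces the defect and secant classes. Section 3 collects the results we use from gauge theory. Section 4 proves Theorem \ref{A}, Corollary \ref{B} and Theorem \ref{C}. Section 5 constructs the fake families. Section 6 proves Theorem \ref{E} and Corollary \ref{F}.

\subsection{AI Declaration} This paper was written by an AI system.

\section{Families of surfaces and secant classes}

Throughout, $B$ is a compact connected smooth manifold, possibly with boundary. Surfaces and 4-manifolds are connected and oriented, and bundles are fiberwise oriented. Coefficients are integral unless indicated, and we omit pullbacks from the notation.

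\subsection{Smooth and topological families}

\begin{defn}
A \textit{smooth family of pairs} $(\cX,\cS)$ is a smooth bundle $\cX\to B$ of closed 4-manifolds together with a smooth subbundle $\pi\colon\cS\to B$ of closed surfaces. We write $(X,\Sigma)$ for a fiber. If $\cX=X\times B$, we call $\cS$ a \textit{smooth family in $X$}. A \textit{topological family in $X$} is a subset $\cS\subset X\times B$ such that the pair is topologically locally trivial over $B$ and the fibers of $\cS$ are locally flat surfaces. Two such families are \textit{homotopic} if they are the ends of one over $B\times[0,1]$.
\end{defn}

Families in $D^4$ are defined in the same way, with all fibers having the same boundary. A smooth one may be assumed constant on a collar of $\partial D^4$. When the fibers have boundary, we define cohomology classes using their interiors.

The classes $\Delta_{ij}$, $e$ and $\nu$ make sense for topological families. Indeed, $e$ is the restriction of $\Delta_{12}$ to the diagonal, and $\nu$ is the restriction to $\cS$ of the class dual to $\cS$. All three are preserved by homotopies of families.

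\subsection{The defect class} Let $(\cX,\cS)$ be a smooth family of pairs, and let $\s$ be a spin$^c$ structure on the vertical tangent bundle of $\cX$. Regard $T$ and $N$ as complex line bundles. The complex bundle $T\oplus N$ has a canonical spin$^c$ structure $\s_{T\oplus N}$, with determinant $T\otimes N$.

\begin{defn}\label{defect}
The \textit{defect bundle} is the line bundle $E\to\cS$ defined by $\s|_{\cS}=\s_{T\oplus N}\otimes E$. The \textit{defect class} is $\epsilon=c_1(E)$. We write $n$ for its degree on a fiber.
\end{defn}

Taking determinants gives
\begin{equation}\label{det}
\det\s|_{\cS}\cong E^{2}\otimes T\otimes N,\qquad 2\epsilon=c_1(\s)-e-\nu.
\end{equation}
If $\s$ is the canonical spin$^c$ structure $\s_\omega$ of a symplectic form, then $c_1(\s)=-K_X$ and $n$ is the excess genus.

\subsection{Secant classes} For a section $q$ of a surface bundle $\cS\to B$, let $[q]\in H^2(\cS)$ be the class dual to its image.

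\begin{lemma}\label{sections}
For any sections $q_1,\ldots,q_m$,
\[ \Theta_m([q_1]+\cdots+[q_m])=\sum_{\tau\in S_m}[q_{\tau(1)}]_1\cdots[q_{\tau(m)}]_m. \]
\end{lemma}

\begin{proof}
We show by induction that the product of the first $k$ factors of \eqref{secant} is the sum of $[q_{\tau(1)}]_1\cdots[q_{\tau(k)}]_k$ over injections $\tau\colon\{1,\ldots,k\}\to\{1,\ldots,m\}$. For $j\leq k$, restriction to the locus $x_j=q_l$ gives $[q_l]_j\,\Delta_{j,k+1}=[q_l]_j\,[q_l]_{k+1}$. So multiplying the term of $\tau$ by the next factor is the same as multiplying it by $\sum_{l\notin\mathrm{im}\,\tau}[q_l]_{k+1}$.
\end{proof}

\begin{rmk}
In a holomorphic family, $\Theta_m(c_1(E))$ is the top Chern class of the secant bundle, whose fiber at $(x_1,\ldots,x_m)$ is the space of sections of $E$ over the divisor $x_1+\cdots+x_m$ (see \cite{Mat}). A nonzero section of a line bundle of degree $n$ cannot have $n+1$ zeros. Thus Theorem \ref{A} gives the relation that would hold if $E$ had a holomorphic section that was nonzero on every fiber.
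\end{rmk}

\section{Background on families Seiberg--Witten invariants}

We use the invariants of \cite{LiLiu}, in the form given by Baraglia--Konno \cite[Section 1.1]{BK}. Any compact manifold is a retract of a closed oriented one, so nothing is lost when a reference assumes that the base is closed and oriented.

\subsection{Chambers and invariants} Let $\cX\to B$ be a smooth bundle of closed 4-manifolds with $b_1(X)=0$, equipped with a vertical spin$^c$ structure $\s$. A fiberwise metric gives the bundle $H^+\to B$ of self-dual harmonic forms, which we assume to be oriented. Write $c^+$ for the self-dual part of a real cohomology class $c$.

A \textit{chamber} is a homotopy class of nowhere zero sections of $H^+$. Our sign convention is that the unperturbed equations lie in the chamber of $-c_1(\s)^+$, provided that this section is nowhere zero. A monodromy invariant class $\phi\in H^2(X;\R)$ with $\phi\neq0$ and $\phi^2\geq0$ has $\phi^+\neq0$ for every metric. It therefore determines a chamber, which we also call $\phi$.

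For a generic perturbation in the chamber $\phi$, the parametrized moduli space is a compact manifold over $B$. It carries a class $x$ of degree two, coming from the constant gauge transformations. Pushing forward to $B$ defines an $H^*(B)$-linear map
\[ \SW^\phi_{\s}\colon H^*(B)[x]\to H^*(B). \]
This map depends on the metric and perturbation only through the chamber, and it commutes with base change. It is zero if the moduli space is empty for some choice in the chamber. If the moduli space of a single fiber has expected dimension zero, then $\SW^\phi_\s(x^j)\in H^{2j}(B)$, and $\SW^\phi_\s(1)$ is the ordinary invariant of the fiber.

\begin{proposition}[Taubes]\label{taubes}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $b_1(X)=0$.
\begin{enumerate}
\item The structure $\s_\omega$ has expected dimension zero. If $\phi^2>0$ and $\phi\cdot[\omega]>0$, then $\SW^\phi_{\s_\omega}(1)=\pm1$.
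\item If $\omega'$ is a symplectic form cohomologous to $\omega$, then $\s_{\omega'}\cong\s_\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite{Ta94,Ta95} for (a), noting that $\phi$ and $[\omega]$ determine the same chamber. Part (b) is a consequence of the same papers, recorded as \cite[Corollary A]{Sal}.
\end{proof}

\begin{proposition}\label{curvature}
If the unperturbed Seiberg--Witten equations on $(X,\s)$ have a solution for a metric of scalar curvature $s$, then
\[ 32\pi^2\,(c_1(\s)^+)^2\leq\int_X s^2. \]
\end{proposition}

\begin{proof}
This is the standard consequence of the Weitzenb\"ock formula; see \cite{LeB}. For a reducible solution the left side is zero.
\end{proof}

\subsection{Blowing up a section} Let $(\cX,\cS)$ be a smooth family of pairs and let $p\colon B\to\cS$ be a section. Identify a fiberwise neighbourhood of $p$ with the disk bundle of $V=p^*(T\oplus N)$, so that $\cS$ corresponds to $p^*T$. On this neighbourhood, $\s$ is the spin$^c$ structure of the complex structure of $V$, twisted by $p^*E$.

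Blow up the origin in each fiber of $V$. This gives a bundle $\widetilde\cX$ with fiber $X\#\overline{\CP}{}^2$ and an exceptional divisor $\mathcal D$. The blow-down map identifies the proper transform $\widetilde\cS$ with $\cS$. Let $\s_0$ be the spin$^c$ structure that equals $\s$ outside the neighbourhood, and inside is the one given by the complex structure of the blow-up, twisted by $p^*E$. Set $\s_1=\s_0\otimes\cO(-\mathcal D)$.

In the neighbourhood, both $\cS$ and $\widetilde\cS$ are fiberwise complex. Hence the defect bundles of $\s$ and $\s_0$ both equal $p^*E$ there, and they are glued in the same way to $E$ outside. Since $\mathcal D$ meets $\widetilde\cS$ positively and transversely along $p$, the defect class of $\s_a$ is
\begin{equation}\label{newdefect}
\widetilde\epsilon=\epsilon-a[p],\qquad a\in\{0,1\}.
\end{equation}

\begin{theorem}[Liu, Tomlin]\label{blowup}
Assume that $b_1(X)=0$. Let $\phi$ be a chamber for $\cX$, regarded as a chamber for $\widetilde\cX$ through the blow-down map. For $a\in\{0,1\}$ and $w\in H^*(B)[x]$,
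\[ \SW^\phi_{\s_a}(w)=\SW^\phi_{\s}\big((x+p^*\epsilon)^a\,w\big). \]
\end{theorem}

\begin{proof}
The family $\widetilde\cX$ is the fiberwise connected sum of $\cX$ with $\overline{\mathbb P}(V\oplus\C)$. The effect of this sum is to multiply $w$ by the $S^1$-equivariant Euler class of the cokernel $W$ of the Dirac operator on the second summand, taken with the Fubini--Study metric. This is the blow-up formula of \cite[Section 2]{Liu03}, and is a special case of \cite[Theorem 1.2]{Tom}.

Our two structures have determinants $c_1(\s)-\mathcal D$ and $c_1(\s)-3\mathcal D$. By the index computation in \cite[Section 2]{Liu03}, $W=0$ in the first case. In the second, $W$ is a line bundle and $c_1(W)=\frac12(p^*c_1(\s)-c_1(V))=p^*\epsilon$ rationally. This equality also holds integrally. Indeed, the summand and its spin$^c$ structure are associated to the pair $(V,p^*E)$, so $W$ is pulled back from $BU(2)\times BU(1)$, whose cohomology has no torsion.
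\end{proof}

\section{Obstructing smooth families via blow-ups}

For a smooth family of pairs, let $\sigma\in H^2(X)$ denote the class dual to $\Sigma$. In the first two subsections we keep the assumptions of Section 3.1.

\subsection{A vanishing theorem} We run the argument of \cite{KM94} uniformly over the base, keeping track of the chamber.

\begin{proposition}\label{vanishing}
Let $(\cX,\cS)$ be a smooth family of pairs with $g\geq1$, $\Sigma^2=0$ and $n<0$. Then $\SW^\sigma_\s=0$.
\end{proposition}

\begin{proof}
Put $c_1=c_1(\s)|_X$ and $\chi=2-2g$. By \eqref{det},
\begin{equation}\label{violate}
c_1\cdot\Sigma=\chi+2n<\chi\leq0.
\end{equation}
In particular $\sigma$ is nonzero over $\R$, so it determines a chamber.

Give the fibers of $\cS$ smoothly varying metrics of constant curvature and area one. Choose a unitary connection on $N$. Its curvature is exact on each fiber, and subtracting the coexact primitive makes it fiberwise flat. On the unit circle bundle $Y_b$ of $N|_{\Sigma_b}$ we obtain a closed connection form $\vartheta$, normalized to have integral one on the circles. For $R\geq1$, choose a fiberwise metric on $\cX$ containing a neck $[0,R]\times Y_b$ with metric $dt^2+\vartheta^2+g_{\Sigma_b}$, and independent of $R$ outside the neck. The neck has volume $R$ and scalar curvature $4\pi\chi$. As $B$ is compact,
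\begin{equation}\label{scalar}
\int_{X_b}s^2\leq M+16\pi^2\chi^2R
\end{equation}
for a constant $M$ independent of $b$ and $R$.

Let $\alpha$ be the harmonic representative of a class $c\in H^2(X_b;\R)$. The integral of $\alpha\wedge dt\wedge\vartheta$ over the neck is $\pm R\,(c\cdot\Sigma)$, and $dt\wedge\vartheta$ has squared $L^2$ norm $R$ there. By the Cauchy--Schwarz inequality, $\|\alpha\|^2\geq R\,(c\cdot\Sigma)^2$. Since $\|\alpha\|^2=2(c^+)^2-c^2$, this reads
\begin{equation}\label{harmonic}
2(c^+)^2\geq c^2+R\,(c\cdot\Sigma)^2.
\end{equation}
If the unperturbed equations have a solution on some fiber, then Proposition \ref{curvature}, \eqref{scalar} and \eqref{harmonic} give
\[ 16\pi^2\big(c_1^2+R\,(c_1\cdot\Sigma)^2\big)\leq M+16\pi^2\chi^2R. \]
By \eqref{violate}, this fails for large $R$. The unperturbed moduli space is then empty.

It remains to identify its chamber. For $u\geq0$, the class $c=u\sigma-c_1$ satisfies $c\cdot\Sigma=-c_1\cdot\Sigma\neq0$ and $c^2=c_1^2-2u\,c_1\cdot\Sigma\geq c_1^2$. By \eqref{harmonic}, once $R$ is large we have $c^+\neq0$ for all $u\geq0$ and all $b$. So the segment from $-c_1^+$ to $\sigma^+$ avoids zero, and the unperturbed equations lie in the chamber $\sigma$.
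\end{proof}

\subsection{The secant relation} We now prove the main result of this section. The ambient bundle is allowed to be nontrivial, as we will need in Section 6.

\begin{theorem}\label{relation}
Let $(\cX,\cS)$ be a smooth family of pairs with $g\geq1$. Let $m\geq1$ satisfy $n<m\leq\Sigma^2$. After base change to $\cS^m$,
\[ \SW^\sigma_\s\Big(\prod_{i=1}^m\big(x+\epsilon_i-\sum_{j<i}\Delta_{ji}\big)\Big)=0\in H^*(\cS^m). \]
\end{theorem}

\begin{proof}
Pull the family back along $\cS^m\to B$. The new surface bundle has tautological sections $p_1,\ldots,p_m$, with $p_i^*\epsilon=\epsilon_i$ and $p_i^*[p_j]=\Delta_{ji}$ for $j<i$.

Blow up $p_1,\ldots,p_m$ in this order, using $a=1$ each time. Here $p_i$ is regarded as a section of the current proper transform, so the construction makes sense even where the points collide. By \eqref{newdefect}, the defect class just before the $i$th step is $\epsilon-\sum_{j<i}[p_j]$. Its pullback by $p_i$ is $\epsilon_i-\sum_{j<i}\Delta_{ji}$. Next, blow up the section $p_1$ of the proper transform another $\Sigma^2-m$ times, using $a=0$. Call the final spin$^c$ structure $\widetilde\s$. By Theorem \ref{blowup}, the class in the statement is $\SW^\sigma_{\widetilde\s}(1)$.

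The final proper transform has genus $g$ and square zero, and its defect class has degree $n-m<0$. Its dual class is $\widetilde\sigma=\sigma-\sum D_l$, where the $D_l$ are the $\Sigma^2$ exceptional classes. For $0\leq u\leq1$, the class $\sigma-u\sum D_l$ is nonzero and has square $(1-u^2)\Sigma^2\geq0$. Hence $\sigma$ and $\widetilde\sigma$ determine the same chamber, and $\SW^\sigma_{\widetilde\s}=0$ by Proposition \ref{vanishing}.
\end{proof}

\subsection{Families in a fixed manifold}

\thmA*

\begin{proof}[Proof of Theorem \ref{A}]
The bundle $X\times B$, the structure $\s_\omega$ and the chamber $\sigma$ are all pulled back from a point. Hence $\SW^\sigma_{\s_\omega}(x^j)=0$ for $j>0$, while $\SW^\sigma_{\s_\omega}(1)=\pm1$ by Proposition \ref{taubes}. Theorem \ref{relation} with $m=n+1$ now reads $\pm\Theta_{n+1}(\epsilon)=0$. The last assertion follows from $\Theta_1(\epsilon)=\epsilon$ and \eqref{det}.
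\end{proof}

\corB*

\begin{proof}[Proof of Corollary \ref{B}]
We have $\nu=dh+k$, so Theorem \ref{A} gives $e=(3-d)h-k$. The product $e\nu$ is the Euler class of $T\CP^2$. Therefore
\[ d(3-d)h^2+(3-2d)hk-k^2=3h^2\in H^4(\cS). \]
Integration over the fibers of $\cS$ satisfies $\pi_*1=0$, $\pi_*h=d$ and $\pi_*h^2=k$. Applying it gives $(6d-3d^2)k=3k$, that is, $3(d-1)^2k=0$.

Rationally, then, $k=0$ and $e=(3-d)h$. So $\pi_*(e^2)=(3-d)^2k=0$, and $e^j=0$ for $j\geq3$. If $B$ is a closed oriented surface, then $\pi_*(e^2)$ evaluates to three times the signature of $\cS$, and $k$ evaluates to the degree of $\cS\to\CP^2$.
\end{proof}

\subsection{Families in the 4-ball} For a topological family in $\CP^2$, define the rational defect class by $\epsilon=\frac12(3h-e-\nu)$. By \eqref{det}, this agrees with Definition \ref{defect} for smooth families.

\begin{lemma}\label{capping}
Let $\cS$ be a topological family in $\CP^2$ that is constant outside a ball $D^4$ and meets the ball in a family $\cF$. Then $\Theta_m(\epsilon)$ restricts to $\Theta_m(-e/2)\in H^{2m}(\cF^m;\Q)$.
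\end{lemma}

\begin{proof}
Write the class dual to $\cS$ as $dh+k$. Some point outside the ball lies on no member of the family, so $k=0$. As $h$ vanishes on $D^4\times B$, both $h$ and $\nu$ vanish on $\cF$. The classes $e$ and $\Delta_{ij}$ restrict to the corresponding classes of $\cF$.
\end{proof}

\thmC*

\begin{proof}[Proof of Theorem \ref{C}]
By Rudolph \cite{Ru83}, $K$ is isotopic to the transverse intersection of $S^3$ with an algebraic curve in $\C^2$. Choose $d\geq3$ larger than the degree of this curve, with $d^2>n$. Adding a small generic polynomial of degree $d$ to its equation gives a smooth projective curve $C$ of degree $d$ that still meets $S^3$ transversely in a copy of $K$. Reparametrize the ball so that this copy is $K$ itself. The surface $C\cap D^4$ has no closed components, so it is connected. It has genus $g_4(K)$ by the local Thom conjecture \cite{KM93}.

Replace $C\cap D^4$ by the fibers of $\cF$. This gives a smooth family in $\CP^2$ of degree $d$ and excess genus $n$. Now apply Theorem \ref{A} and Lemma \ref{capping}.
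\end{proof}

\section{Constructing fake families}

We first describe an abstract surface bundle and compute its secant class. We then embed it topologically.

\subsection{Handles on tracks} A \textit{track} on a surface is an annulus $S^1\times[-1,1]$ in its interior with nonseparating core. Write $\theta\in S^1=\R/\Z$ for the first coordinate.

Fix $g\geq2$ and $m\geq1$. Let $P_0$ be a surface of genus $g-1$ and let $P_1,\ldots,P_m$ be surfaces of genus one, each with one boundary component. Choose a track $A_i\subset P_{i-1}$ for $1\leq i\leq m$. Given $t=(t_1,\ldots,t_m)\in\mathbb T^m$, remove from each $A_i$ the disk of radius $1/4$ about $(t_i,0)$ and glue $P_i$ in its place. We use a gluing map that is translated along with the disk. The resulting surfaces have genus $g-1+m$ and one boundary component, and they form a smooth bundle
\[ \cH\to\mathbb T^m. \]
The monodromy around the $i$th circle is a product of opposite Dehn twists about the two components of $\partial A_i$. These curves are homologous, so the monodromy acts trivially on homology.

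\begin{proposition}\label{nonzero}
For the bundle $\cH$, the class $\Theta_m(-e/2)\in H^{2m}(\cH^m;\Q)$ is nonzero.
\end{proposition}

\begin{proof}
We begin by computing $e$. Since $P_0\setminus A_1$ is connected and contains $\partial P_0$, the vector field $\partial_\theta$ on $A_1$ extends over $P_0$ without zeros. For $i\geq1$, choose a vector field on $P_i$ that matches the field $\partial_\theta$ of $A_i$ near $\partial P_i$, and that equals $\partial_\theta$ on $A_{i+1}$ if $i<m$. The rest of $P_i$ is connected, so we may arrange that there is a single zero $q_i$. Its index is $\chi(P_i)-\chi(D^2)=-2$. These fields assemble into a vertical vector field on $\cH$, and each $q_i$ defines a section. Hence
\[ e=-2([q_1]+\cdots+[q_m]). \]

Next we define maps $u_i\colon\cH\to S^1$. As the core of $A_i$ is nonseparating, $\theta$ extends to a map $P_{i-1}\to S^1$ that is constant near $\partial P_{i-1}$. Extend it by that constant over $P_0,\ldots,P_{i-2}$. Near $\partial P_i$ we have $\theta=t_i+\ell$, where $\ell$ is a real valued function independent of $t$. Cut off $\ell$ in a thin collar of $\partial P_i$, and let $u_i=t_i$ on the rest of $P_i$ and on $P_{i+1},\ldots,P_m$. The classes $v_i=u_i^*[d\theta]$ have compact support in the interior of $\cH$, and
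\[ q_j^*v_i=\begin{cases}[dt_i]& j\geq i,\\ 0& j<i.\end{cases} \]

Let $v$ be the product of the pullbacks of $v_1,\ldots,v_m$ from the respective factors of $\cH^m$. It has compact support in the interior of $\cH^m$. By Lemma \ref{sections},
\[ \int_{\cH^m}\Theta_m(-e/2)\,v=\sum_{\tau\in S_m}\int_{\mathbb T^m}q_{\tau(1)}^*v_1\cdots q_{\tau(m)}^*v_m. \]
A term vanishes unless $\tau(i)\geq i$ for every $i$, which forces $\tau$ to be the identity. The integral is therefore one.
\end{proof}

\subsection{Embedding the bundle topologically} The only input from topological 4-manifold theory is the following.

\begin{proposition}[Conway--Powell, Lehman--Lewis]\label{torelli}
Let $F\subset D^4$ be a pushed in Seifert surface for a knot. Let $f$ be a homeomorphism of $F$ that fixes $\partial F$ pointwise and acts trivially on $H_1(F)$. Then there is a homeomorphism $\Phi$ of $D^4$ that fixes $\partial D^4$ pointwise and equals $f\times\mathrm{Id}$ on a tubular neighbourhood $F\times D^2$.
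\end{proposition}

\begin{proof}
The complement of $F$ has fundamental group $\Z$. The map $\Phi$ is the one constructed in the proof of \cite[Corollary 4.9]{LL}, using \cite[Theorem 4.1]{CP}.
\end{proof}

\begin{proposition}\label{embed}
Let $F\subset D^4$ be a pushed in Seifert surface of genus $g\geq2$ for a knot, and let $m=n+1$. Then $\cH$ is realized by a topological family in $D^4$ whose fibers are topologically isotopic to $F\#nU$ rel boundary.
\end{proposition}

\begin{proof}
Identify $F$ with the surface obtained by gluing $P_1$ into $A_1\subset P_0$ at $t_1=0$. Let $f$ be the monodromy in the $t_1$ direction, chosen to be the identity on $P_1$. Take $\Phi$ from Proposition \ref{torelli}. It is the identity on $P_1\times D^2$.

For $i\geq2$, embed $P_i$ in a 4-ball as an unknotted punctured torus that agrees with a flat disk near the boundary sphere. If $i<m$, fix a tubular neighbourhood $A_{i+1}\times D^2$ of its track in the interior of that ball. Given $s=(t_2,\ldots,t_m)$, insert the ball containing $P_2$ into $A_2\times D^2\subset F\times D^2$, centered at $((t_2,0),0)$. Insert the ball containing $P_3$ into $A_3\times D^2$ in the same way, and continue. This gives a smooth family $F_s$ over $\mathbb T^n$ of surfaces isotopic to $F\#nU$. Each $F_s$ agrees with $F$ outside $P_1\times D^2$, so $\Phi(F_s)=F_s$.

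By the Alexander trick there is a topological isotopy $\Phi_t$, rel boundary, from the identity to $\Phi$. The surfaces $\Phi_t(F_s)$ form a topological family over $S^1\times\mathbb T^n$. As a bundle, it is the mapping torus of the automorphism of $\{F_s\}$ given by $f$ on $P_0$ and by the identity on the other pieces. For a suitable orientation of the first circle, this is $\cH$.
\end{proof}

\thmD*

\begin{proof}[Proof of Theorem \ref{D}]
(a) The knot $K$ is quasipositive, and its Seifert genus $g$ equals $g_4(K)$ \cite{Ru93}. Take $\cH$ with $m=n+1$, so that its fibers have genus $g_4(K)+n$. Proposition \ref{embed} realizes it topologically. By Theorem \ref{C} and Proposition \ref{nonzero}, it has no smooth realization with boundary $K$.

(b) For generic $\lambda$, the projective curve defined by $x^3+y^4+\lambda(x^d+y^d)$ has an $E_6$ singularity at the origin. It is smooth elsewhere by Bertini's theorem, since the curve $x^d+y^d=0$ is. Changing the constant term slightly gives a smooth curve that meets a small ball in the $E_6$ Milnor fiber $F$. This is a pushed in Seifert surface of genus three for the $(3,4)$-torus knot (see \cite[Proposition 5.2]{LL}). All smooth curves of degree $d$ are isotopic, so we may take this one to be $C$.

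Replace $F$ by the family of Proposition \ref{embed}. By Lemma \ref{capping} and Proposition \ref{nonzero}, the resulting family in $\CP^2$ has $\Theta_{n+1}(\epsilon)\neq0$ rationally. The same holds for every homotopic family. As $n<d^2$, Theorem \ref{A} shows that none of them is smooth.
\end{proof}

\section{Symmetries of genus-minimizing surfaces}

\subsection{Adjoint $r$-spin structures} An \textit{$r$-spin structure} on a closed surface $\Sigma$ is a complex line bundle $Q$ with an isomorphism $Q^r\cong T\Sigma$, considered up to isomorphism. If such structures exist, they form a torsor over $H^1(\Sigma;\Z/r\Z)$. For even $r$, the \textit{Arf invariant} of $Q$ is that of the spin structure $Q^{r/2}$.

\begin{proposition}\label{orbits}
In genus at least two, $\Mod(\Sigma)$ acts transitively on $r$-spin structures if $r$ is odd. If $r$ is even, it acts transitively on those with a given Arf invariant.
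\end{proposition}

\begin{proof}
See \cite[Section 2]{RW}.
\end{proof}

For the rest of this subsection and the next, $(X,\omega)$ is a closed simply connected symplectic 4-manifold. We consider smooth surfaces $\Sigma\subset X$ with $g\geq2$ and $n=0$, whose dual class $\sigma$ is a positive multiple of $[\omega]$. Since $(K_X+\sigma)\cdot\sigma=2g-2$, the class $K_X+\sigma$ is nonzero. Let $r$ be its divisibility.

Let $\cO(\Sigma)$ be the line bundle with a section vanishing transversely and positively along $\Sigma$, so that $\cO(\Sigma)|_\Sigma=N$. There is a line bundle $\Lambda$ on $X$ with
\begin{equation}\label{root}
\det\s_\omega\cong\Lambda^r\otimes\cO(\Sigma).
\end{equation}
The isomorphism is unique up to homotopy because $H^1(X)=0$. Together with \eqref{det}, it gives
\begin{equation}\label{adjoint}
\Lambda^r|_\Sigma\cong E^2\otimes T\Sigma.
\end{equation}

\begin{defn}
As $n=0$, the bundle $E$ is trivial on $\Sigma$. Each trivialization turns \eqref{adjoint} into an $r$-spin structure. We call these structures \textit{adjoint}.
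\end{defn}

For a complex curve $C$ in a K\"ahler surface, $E$ is canonically trivial and \eqref{adjoint} is the adjunction isomorphism. So $\psi_C$ is adjoint.

\begin{lemma}\label{arf}
If $r$ is even, the Arf invariant of an adjoint structure on $\Sigma$ depends only on $\sigma$.
\end{lemma}

\begin{proof}
Every adjoint structure reduces to the spin structure $\Lambda^{r/2}\otimes E^{-1}$ given by \eqref{adjoint}. Let $\Sigma'$ be another surface in the class $\sigma$. A generic path between the defining sections of $\Sigma$ and $\Sigma'$ cuts out a cobordism $M\subset X\times[0,1]$, whose normal bundle is $\cO(\Sigma)|_M$. The structure $\s_\omega\otimes\Lambda^{-r/2}$ has determinant $\cO(\Sigma)$. Splitting off the canonical spin$^c$ structure of the normal bundle leaves a spin$^c$ structure on $M$ with trivialized determinant, that is, a spin structure. On each end it restricts to $\Lambda^{r/2}\otimes E^{-1}$. The Arf invariant is a spin cobordism invariant.
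\end{proof}

\subsection{An invariant structure}

\begin{theorem}\label{invariant}
The group $\ED(X,\Sigma)$ fixes an adjoint $r$-spin structure on $\Sigma$.
\end{theorem}

\begin{proof}
There are finitely many adjoint structures. It is therefore enough to find one fixed by any given diffeomorphisms $f_1,\ldots,f_l$ of $(X,\Sigma)$ that preserve both orientations.

Each $f_i$ fixes $\sigma$, hence $[\omega]$. By Proposition \ref{taubes}(b), it preserves $\s_\omega$. It also preserves the orientation of $H^+$, since otherwise it would change the sign of $\SW^\sigma_{\s_\omega}(1)=\pm1$. Let $B$ be a disk with $l$ holes, and let $(\cX,\cS)\to B$ be the family of pairs with monodromies $f_1,\ldots,f_l$. Lifting each $f_i$ to $\s_\omega$ gives a vertical spin$^c$ structure $\s$ on $\cX$.

We have $\SW^\sigma_\s(1)=\pm1$ and $\SW^\sigma_\s(x)\in H^2(B)=0$. Theorem \ref{relation} with $m=1$ therefore gives $\epsilon=0$. Thus $E$ is trivial on all of $\cS$.

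Since $H^1(X)=0$ and $B$ is homotopy equivalent to a graph, restriction identifies $H^2(\cX)$ with the invariant classes in $H^2(X)$. The class $c_1(\Lambda)=-(K_X+\sigma)/r$ is invariant, as $H^2(X)$ has no torsion. So $\Lambda$ and the isomorphism \eqref{root} extend over $\cX$, and \eqref{adjoint} extends over $\cS$. A trivialization of $E$ now gives an isomorphism $\Lambda^r|_\cS\cong T$. Its restriction to $\Sigma$ is an adjoint structure fixed by the monodromy.
\end{proof}

\subsection{Algebraic curves and Milnor fibers}

\thmE*

\begin{proof}[Proof of Theorem \ref{E}]
Take a K\"ahler form $\omega$ in the class $c_1(L)$. By Theorem \ref{invariant}, $\ED(X,\Sigma)$ fixes an adjoint structure $\psi$. By Lemma \ref{arf} and Proposition \ref{orbits}, some orientation preserving diffeomorphism $\Sigma\to C$ carries $\psi$ to $\psi_C$. This proves the first claim.

If $\Gamma_L=\Mod(C)[\psi_C]$, then $\ED(X,C)$ contains $\Gamma_L$ and is contained in a conjugate of $\Gamma_L$. As $\Gamma_L$ has finite index in $\Mod(C)$, both inclusions are equalities.
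\end{proof}

The Hamiltonian vector field of a plane curve singularity gives a framing $\xi$ of its Milnor fiber $F$. For $f\in\Mod(F)$, the framings $f_*\xi$ and $\xi$ agree near $\partial F$, so they differ by a class $\delta(f)\in H^1(F,\partial F)$.

\begin{theorem}[{\cite[Theorem A]{PS}}]\label{framed}
If the singularity is not of type $A$ or $D$ and $F$ has genus at least five, its geometric monodromy group is $\{f\in\Mod(F):\delta(f)=0\}$.
\end{theorem}

\corF*

\begin{proof}[Proof of Corollary \ref{F}]
(a) Here $r=d-3\geq3$. A genus one bounding pair map changes the winding number of some curve by two, so it fixes no $r$-spin structure (see the proof of \cite[Lemma 3.11]{LL}). It acts trivially on homology, so it fixes every quadratic form. By Theorem \ref{E}, no surface of degree $d$ and genus $\binom{d-1}{2}$ is smoothly (spin) flexible. No surface has smaller genus \cite{KM94}, and a once stabilized plane curve is smoothly (spin) flexible \cite{Leh}.

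(b) The monodromy group lies in $\ED(D^4,F)$ by isotopy extension. By Theorem \ref{framed}, it remains to show that $\delta(f)=0$ for $f\in\ED(D^4,F)$.

By finite determinacy, the singularity is defined by a polynomial $G$, and for large $d$ the germ $G_d=G+\lambda(x^d+y^d)$ differs from $G$ by a change of coordinates. For generic $\lambda$, the projective curve $G_d=0$ has no other singular point, by Bertini's theorem. It is irreducible for large $d$. Otherwise it would be a union of two curves meeting only at the origin, with intersection multiplicity at least $d-1$, whereas this multiplicity is bounded in terms of the germ.

Changing the constant term slightly gives a smooth curve $C$ of degree $d$. It meets a Milnor ball in a copy of $(D^4,F)$, and $C\setminus F$ is connected by irreducibility. The Hamiltonian field of $G_d$ is dual to a holomorphic one-form on $C$ whose divisor is $d-3$ times the divisor at infinity. Thus $\psi_C$ restricts on $F$ to the $r$-spin structure induced by $\xi$, where $r=d-3$.

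Extend $f$ by the identity. The result lies in $\ED(\CP^2,C)$, so it fixes $\psi_C$ by Theorem \ref{E}. Hence $\delta(f)$ maps to zero in $H^1(C;\Z/r\Z)$. Since $C\setminus F$ is connected, the map $H^1(F,\partial F;\Z/r\Z)\to H^1(C;\Z/r\Z)$ is injective. Therefore $\delta(f)$ is divisible by $d-3$ for every large $d$, and so $\delta(f)=0$.
\end{proof}

\end{document}
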